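# Global stability of affine partially hyperbolic maps and of products of Anosov flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fisher, Potrie and Sambarino proved that every partially hyperbolic deformation of a linear Anosov map of a torus is dynamically coherent. We extend this to every affine map of every compact homogeneous space $\Gamma\backslash G$, with any partially hyperbolic splitting. If the center is a subalgebra, every deformation is dynamically coherent, plaque expansive and leaf conjugate to the affine map. Otherwise no deformation is dynamically coherent. The method also gives global stability for products of Anosov flows, settling two cases left open by Martinchich.

## 1. Introduction

### 1.1. Definitions

Let $M$ be a closed connected manifold. Let $\mathrm{PH}(M)$ be the space of $C^1$ diffeomorphisms with a pointwise dominated splitting $TM=E^s\oplus E^c\oplus E^u$, where $E^s$ is uniformly contracted and $E^u$ is uniformly expanded. The dimensions of the bundles are fixed and may be zero. This space is $C^1$-open, and the bundles depend continuously on the map. Write $\mathcal C(f)$ for the connected component of $f$.

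A *foliation* means a topological foliation with $C^1$ leaves tangent to a continuous distribution. The map $f$ is *dynamically coherent* if it has invariant foliations $W^{cs},W^{cu}$ tangent to $E^{cs}=E^s\oplus E^c$ and $E^{cu}=E^c\oplus E^u$. A *coherent system* is such a map with a choice of these foliations. They intersect in a center foliation $W^c$, and they are subfoliated by the strong foliations $W^s$ and $W^u$ respectively [BW].

The system is *plaque expansive* if, for some $\delta>0$, any two bi-infinite $\delta$-pseudo-orbits that jump along center plaques and stay $\delta$-close lie in common center plaques.

Two continuous maps into $M$ are *center-homotopic*, written $\simeq$, if they are joined by a homotopy each of whose tracks lies in a center leaf. Coherent systems $f,g$ on $M$ are *equivalent* if some homeomorphism $h$, homotopic to the identity, sends $W_f^*$ to $W_g^*$ for $*=cs,cu,c$ and satisfies $hf\simeq gh$. This is an equivalence relation, and it implies leaf conjugacy.

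A coherent system $f$ is **globally stable** if every $g\in\mathcal C(f)$ has foliations making it a plaque expansive coherent system equivalent to $f$.

### 1.2. Previous results

Hirsch, Pugh and Shub [HPS] proved that plaque expansive center foliations persist under small perturbations. The best results I know for whole components, in arbitrary dimension, are the following.

- Fisher, Potrie and Sambarino [FPS] proved coherence and leaf conjugacy on the component of a linear Anosov map of a torus.
- Piñeyrúa [Pi] proved coherence on the component of an Anosov automorphism of a nilmanifold whose center is a subalgebra.
- Piñeyrúa and Sambarino [PS] proved coherence and leaf conjugacy on components of *fibered lifted* systems, which include non-Anosov toral automorphisms. In the universal cover they require global product structure. They also require that Hausdorff distance between center leaves be finite and metrize the leaf space, and that the induced map be hyperbolic.
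- Martinchich [Ma] treated discretized Anosov flows and uniformly compact center foliations, in both cases with one-dimensional center. See [BFP] for dimension three.

Martinchich asked whether global stability always holds for plaque expansive systems [Ma, Question 1]. He singled out $\varphi_1\times\mathrm{Id}$ and $\varphi_1\times\varphi_1$, for an Anosov flow $\varphi$, as open cases.

### 1.3. New results

Let $G$ be any connected Lie group, $\Gamma$ a discrete cocompact subgroup, and $M=\Gamma\backslash G$. We may assume that $G$ is simply connected. An *affine map* is
$$f(\Gamma x)=\Gamma A_0(x)b,$$
where $b\in G$ and $A_0$ is an automorphism with $A_0\Gamma=\Gamma$. With $A(y)=b^{-1}A_0(y)b$, we have $f(zy)=f(z)A(y)$ for $z\in M$ and $y\in G$.

Let $\mathfrak g_w$ be the sum of the generalized eigenspaces of $DA$ with eigenvalues of modulus $e^w$. Then $[\mathfrak g_w,\mathfrak g_{w'}]\subset\mathfrak g_{w+w'}$. In a left-invariant frame, $Df$ is the constant map $DA$. So every partially hyperbolic splitting of $f$ has the form
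$$\mathfrak g^s=\bigoplus_{w<w_-}\mathfrak g_w,\qquad \mathfrak g^c=\bigoplus_{w_-\le w\le w_+}\mathfrak g_w,\qquad \mathfrak g^u=\bigoplus_{w>w_+}\mathfrak g_w,$$
with $w_-\le0\le w_+$. If $\mathfrak g^c$ is a subalgebra, then so are $\mathfrak g^{cs}$ and $\mathfrak g^{cu}$, and their coset foliations make $f$ a coherent system.

**Theorem A.** *Let $f$ be an affine map of $\Gamma\backslash G$, with any partially hyperbolic splitting.*

1. *If $\mathfrak g^c$ is a subalgebra, then $f$ is globally stable.*
2. *Otherwise no element of $\mathcal C(f)$ is dynamically coherent.*

The Main Theorem of [FPS] is the case of a hyperbolic automorphism of $G=\mathbb R^d$. Part 1 also covers, for example, diagonal translations of compact quotients of $\mathrm{SL}_n(\mathbb R)$, $n\ge3$. There the center has dimension at least two, and distinct lifted center leaves can be asymptotic, so neither [Ma] nor [PS] applies. Part 2 confirms a suggestion in the introduction of [FPS]. It also answers [Pi, Question 1.1] for isotopies through partially hyperbolic maps.

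We use two operations on coherent systems.

- A *product* $f_1\times f_2$ carries the product foliations. We assume that the sum of the splittings is partially hyperbolic.
- A system $f'$ is a *center extension* of $f$, and $f$ a *center quotient* of $f'$, if there is a smooth fibre bundle $q:M'\to M$ with the following properties: $qf'=fq$, the foliations $W^{cs},W^{cu}$ of $f'$ are the pullbacks of those of $f$, and $Dq$ maps $E^s_{f'},E^u_{f'}$ isomorphically onto $E^s_f,E^u_f$.

**Theorem B.** *Every system obtained from the following ones by finitely many products, center extensions, center quotients and equivalences is globally stable:*

1. *affine maps whose center is a subalgebra;*
2. *time-one maps of Anosov flows;*
3. *coherent systems that lift to a covering space in which any two distinct center leaves are at positive distance.*

This settles both examples of Martinchich, for all Anosov flows. It also covers frame flows in negative curvature, elements of Weyl chamber flows on closed manifolds, and all coherent systems with compact center leaves.

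Class 3 contains the systems of [PS]. Their projection to the metric space of center leaves is continuous and equivariant under a cocompact isometric action, hence uniformly continuous. So leaves at distance zero coincide.

Martinchich's question for arbitrary plaque expansive systems is not settled here. Section 6 shows that the restriction to $\mathcal C(f)$ cannot be dropped, even on $\mathbb T^4$.

**Method and credit.** The open-and-closed strategy comes from [FPS]. The use of a uniform version of the graph transform of [HPS] comes from [BFP] and [Ma]; we prove the version we need for every center dimension. The new ingredient is a property of center holonomy, resembling the Schwarz lemma, that is invariant under equivalence. It replaces the Franks semiconjugacy. To verify it on semisimple groups we use a cross-ratio, as in Zimmer's Carathéodory metrics on domains in flag manifolds [Z].

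## 2. The shrinking property

A **nest** for a coherent system $f$ consists of spaces $D_0\supset D_1\supset\cdots$, each homeomorphic to a closed ball, and continuous maps $e_n:D_n\to M$. We require constants $r,\varepsilon>0$ such that for all $n$:

- **(N1)** $e_n(D_n)$ lies in an unstable leaf and has leaf diameter at most $r$;
- **(N2)** $e_{n+1}\simeq f\circ e_n|_{D_{n+1}}$;
- **(N3)** $W^u_\varepsilon(e_n(p))\subset e_n(D_n)$ for every $p\in D_{n+1}$.

Here $W^u_\varepsilon$ denotes a ball in the leaf metric. The maps $e_n$ need not be injective.

The set $K=\bigcap D_n$ is nonempty, compact and connected. The nest is *trivial* if $e_0$ is constant on $K$. We call $f$ **shrinking** if all nests for $f$ and for $f^{-1}$ are trivial. All our hypotheses are symmetric under inversion, so we only discuss nests for $f$.

**Theorem C.** *Every shrinking coherent system is globally stable.*

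**Lemma 1.** *A system equivalent to a shrinking system is shrinking.*

*Proof.* Let $f$ be shrinking and let $h$ be an equivalence with $hg\simeq fh$. By uniform continuity, $h$ and $h^{-1}$ send small plaques into small plaques.

For $z\in M$ define $q_z:W^u_{g,\mathrm{loc}}(z)\to W^u_{f,\mathrm{loc}}(hz)$ by applying $h$ and then sliding along center plaques inside the $cu$-plaque of $hz$. Then $q_z\simeq h$. The same construction with $h^{-1}$ inverts $q_z$ on balls of uniform radius. By compactness, the maps $q_z$ and their inverses are equicontinuous.

Take a nest for $g$. Replacing every $e_n$ by $g^{-N}e_n$ gives a nest with $r$ as small as we like, and does not affect triviality. Fix $p_0\in K$ and put $z_n=e_n(p_0)$. The maps $q_{z_n}e_n$ satisfy (N1) and (N3) by equicontinuity. They satisfy (N2) for $f$ because, on $D_{n+1}$,
$$q_{z_{n+1}}e_{n+1}\simeq he_{n+1}\simeq hge_n\simeq fhe_n\simeq fq_{z_n}e_n.$$
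So $q_{z_0}e_0$ is constant on $K$, and hence so is $e_0$. ∎

## 3. Proof of Theorem C

### 3.1. A uniform scale

Fix any $g_*\in\mathrm{PH}(M)$, not assumed coherent. By [Go], there is an adapted metric, in which the contraction, expansion and domination inequalities hold for one iterate. Make the three bundles orthogonal; the metric is then continuous. There are constants $1<\lambda\le\Lambda$ such that every $T=Dg_*(x)$ satisfies
$$m(T^u)\ge\lambda\max(1,\|T^{cs}\|),\quad m((T^s)^{-1})\ge\lambda\max(1,\|(T^{cu})^{-1}\|),\quad\|T^{\pm1}\|\le\Lambda,\tag{1}$$
where $m$ is the conorm. Fix
$$\lambda'\in(1,\lambda),\qquad\delta=(1-1/\lambda')/100,\qquad\rho=100\Lambda^2.$$

Now make three choices, in order.

1. Approximate the metric and the splitting by a smooth metric and a smooth orthogonal splitting $N^s\oplus N^c\oplus N^u$.
2. Multiply the metric by a large constant.
3. Choose a small $C^1$-neighborhood $\mathcal U$ of $g_*$.

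We write $o(1)$ for quantities that these choices make arbitrarily small, uniformly over points of $M$, maps in $\mathcal U$, and the submanifolds below. "Close" means $o(1)$-close. We impose finitely many smallness conditions, involving only $\lambda,\lambda',\Lambda$. **Thus $\mathcal U$ depends only on $g_*$, and not on any foliation.**

The following facts hold in exponential charts, on balls of radius $\rho$.

- The metric is close to Euclidean. The bundles $N^*$ and $E_f^*$, for $f\in\mathcal U$, are close to the coordinate directions. Changes of chart are $C^1$-close to isometries respecting these directions.
- For $f,g\in\mathcal U$, the map $g$, read in the charts at $x$ and $fx$, is $C^1$-close to a block diagonal linear map $T$ satisfying (1). The corresponding statement holds for inverses.
- A complete immersed $C^1$ manifold with tangent spaces $E_f^*$ contains a *plaque* around each of its points. This is a graph of slope $o(1)$ over the ball of radius $\rho/2$ in $N^*$. To obtain it, lift radial segments using completeness.

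Plaques of a foliation vary continuously with their center. Write $x\sim_*y$ if $x,y$ lie on the same leaf of $W^*$ at leaf distance less than $\rho/10$. That distance is then $(1+o(1))d(x,y)$. Hence, among points at mutual distance at most $5\Lambda^2$, the relation $\sim_*$ is transitive. For such points, $x\sim_cy$ if and only if $x\sim_{cs}y$ and $x\sim_{cu}y$.

### 3.2. Continuation of leaves

A *$cs$-family* for $f$ is a triple $(L,\iota,\hat f)$ such that:

- $L$ is a nonempty $C^1$ manifold, possibly with uncountably many components;
- $\iota:L\to M$ is a $C^1$ immersion with tangent spaces $E_f^{cs}$, inducing a complete metric on each component;
- $\hat f$ is a diffeomorphism of $L$ with $\iota\hat f=f\iota$.

An invariant foliation tangent to $E_f^{cs}$ gives a $cs$-family, where $L$ is $M$ with the leaf topology.

**Lemma 2.** *Let $f,g\in\mathcal U$ and let $(L,\iota,\hat f)$ be a $cs$-family for $f$. Then $g$ has a $cs$-family $(L,j,\hat g)$ with*
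$$d(jx,\iota x)=o(1),\qquad d_L(\hat gx,\hat fx)=o(1),\qquad|Dj\,v|=(1+o(1))|D\iota\,v|.$$
*The map $j$ is injective on each plaque. If the original family is a foliation, then $j$ is continuous as a map $M\to M$.*

*Proof.* On the bundle $\iota^*N^u$ over $L$, put $P(x,v)=\exp_{\iota x}v$. Around $x\in L$, use coordinates $(a,b)\in N^{cs}_{\iota x}\oplus N^u_{\iota x}$. Here $a$ parametrizes the plaque as a graph, and $b$ represents $v$ in a smooth orthonormal frame that is $C^1$-close to constant. In these coordinates $P$ is $C^1$-close to the identity, so it is an embedding there.

For $|v|\le2$, let $\Phi(x,v)$ be the unique point in the coordinate neighborhood of $\hat fx$ with
$$P\Phi(x,v)=gP(x,v).$$
The map $\Phi$ is $C^1$. In the coordinates at $x$ and $\hat fx$ it is $C^1$-close to $(T^{cs}a,T^ub)$. The same construction with $\hat f^{-1}$ and $g^{-1}$ inverts $\Phi$ wherever the composition is defined.

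By (1), the coordinate differences of two points and of their images satisfy
$$|\Delta a|\le|\Delta b|\quad\Longrightarrow\quad|\Delta b'|\ge\lambda'|\Delta b|\ \text{ and }\ |\Delta a'|\le|\Delta b'|/\lambda'.\tag{2}$$
This remains true after recentering the coordinates, since coordinate changes are $C^1$-close to isometries respecting the two directions.

*The invariant section.* Let $\mathcal T=\{|v|\le1\}$. A *vertical disc* is the graph, in the coordinates at some point, of a $1$-Lipschitz function $a(b)$ on $\{|b|\le1\}$ with $a(0)=0$.

On such a disc, $b\mapsto b'$ differs from $T^u$ by a map whose size and Lipschitz constant are $o(1)$. So it is injective and covers the unit ball. By (2), the image of a vertical disc therefore meets $\mathcal T$ in a vertical disc.

Apply this repeatedly to a fibre of $\mathcal T$. The points of the fibre whose first $n$ iterates lie in $\mathcal T$ form nested nonempty compact sets, of diameter at most $2(\lambda')^{-n}$. Thus the set $\Sigma$ of points whose whole forward orbit lies in $\mathcal T$ is the graph of a section $\sigma$. Since $\Sigma$ is closed, $\sigma$ is continuous.

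The estimate $|v'|\ge\lambda|v|-o(1)$ gives $\sup|\sigma|=o(1)$. Hence $\Phi^{-1}\Sigma\subset\mathcal T$, and so $\Phi\Sigma=\Sigma$. Define $j$ and $\hat g$ by
$$jx=P(x,\sigma x),\qquad\Phi(x,\sigma x)=(\hat gx,\sigma(\hat gx)).$$

*Regularity.* Two distinct points of $\Sigma$ cannot satisfy $|\Delta a|\le|\Delta b|$. Otherwise (2) would apply to all their iterates and force exponential growth of $|\Delta b|$, although $|\Delta b|=o(1)$ on $\Sigma$.

Let $w$ be a limit of normalized chords of $\Sigma$ at a point. Suppose $DP(w)\notin E_g^{cs}$. By domination, some $D\Phi^n(w)$ lies in the open cone $|\Delta a|<|\Delta b|$. Then so do some chords of $\Sigma$, a contradiction.

All limiting chords therefore lie in $DP^{-1}(E_g^{cs})$. This is a continuous field of graphs of slope $o(1)$ over the $a$-direction. It follows that $\sigma$ is $C^1$ and that $\Sigma$ has these tangent spaces. This gives the estimate on $Dj$, and hence completeness. Injectivity of $j$ on plaques follows from that of $P$.

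*Foliations.* If the family is a foliation, continuity of plaques makes $\Phi$ continuous for the ordinary topology of the bundle $N^u\to M$. So $\Sigma$ is closed in the compact unit disc bundle, and $\sigma$ is continuous on $M$. ∎

### 3.3. Expansivity at the uniform scale

**Lemma 3.** *Let $f\in\mathcal U$ be a shrinking coherent system. Suppose that for all $n\ge0$,*
$$fx_n\sim_{cs}x_{n+1},\qquad fy_n\sim_{cs}y_{n+1},$$
*and that $d(fx_n,x_{n+1})$, $d(fy_n,y_{n+1})$ and $d(x_n,y_n)$ are at most $\delta$. Then $x_0\sim_{cs}y_0$.*

*Proof.* We first construct $z_n\in W^s_{1/10}(x_n)$ with $z_0=x_0$ and $fz_n\sim_cz_{n+1}$. Given $z_n$, consider the center plaque of $fz_n$ and the stable plaque of $x_{n+1}$. They are almost orthogonal graphs of complementary dimension in one $cs$-plaque, so they meet at a single point $z_{n+1}$. Its leaf distances from $x_{n+1}$ and from $fz_n$ are at most
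$$(1+o(1))\,d(fz_n,x_{n+1})\le\frac1{10\lambda'}+2\delta<\frac1{10}.$$

Let $B_n$ be the part of the unstable plaque of $z_n$ over the closed unit ball of $N^u$. Sliding along center plaques inside a $cu$-plaque embeds $B_{n+1}$ in the unstable plaque of $fz_n$. This map $H_n$ sends $z_{n+1}$ to $fz_n$ and changes the $N^u$-coordinate by $o(1)$. It is center-homotopic to the inclusion, by linear interpolation of the $N^c$-coordinate in each plaque.

Thus $\psi_n=f^{-1}H_n$ embeds $B_{n+1}$ in the part of $B_n$ over the ball of radius $1/\lambda'$. Put
$$D_n=\psi_0\cdots\psi_{n-1}(B_n),\qquad e_n=(\psi_0\cdots\psi_{n-1})^{-1}:D_n\to B_n.$$
On $D_{n+1}$ we have $fe_n=H_ne_{n+1}$. So this is a nest, with $\varepsilon=(1-1/\lambda')/2$. Since $e_0$ is the inclusion and $f$ is shrinking, $\bigcap D_n=\{z_0\}$.

Let $w_n$ be the intersection of $B_n$ with the $cs$-plaque of $y_n$. Both $fw_n$ and $H_nw_{n+1}$ lie on the unstable plaque of $fz_n$ and on the $cs$-plaque of $y_{n+1}$. They are therefore equal, so $w_n=\psi_nw_{n+1}$. Hence $w_0\in\bigcap D_n$, which gives $w_0=x_0$. ∎

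### 3.4. The equivalence

**Proposition 4.** *If $f\in\mathcal U$ is a shrinking coherent system, then every $g\in\mathcal U$ has foliations making it a coherent system equivalent to $f$.*

*Proof.* Apply Lemma 2 to $W_f^{cs}$. Suppose $jx=jy$. Then $j\hat g^nx=j\hat g^ny$ for all $n$, so the sequences $\hat g^nx$ and $\hat g^ny$ satisfy the hypotheses of Lemma 3. Thus $x\sim_{cs}y$, and $x=y$ because $j$ is injective on plaques.

By invariance of domain, $j^{cs}:=j$ is a homeomorphism of $M$. So $W_g^{cs}:=j^{cs}W_f^{cs}$ is a $g$-invariant foliation tangent to $E_g^{cs}$. The same argument for the inverses gives $j^{cu}$ and $W_g^{cu}$. For $*=cs,cu$ and $d(x,y)\le1$, the estimates of Lemma 2 give
$$x\sim_*y\iff j^*x\sim_*j^*y,\qquad\qquad gj^*x\sim_*j^*fx.\tag{3}$$
Relations between image points refer to the foliations of $g$.

Define $h(x)$ as the intersection of three discs:

- the local disc $\exp_x(N^s\oplus N^u)$;
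- the $cs$-plaque of $g$ at $j^{cs}x$;
- the $cu$-plaque of $g$ at $j^{cu}x$.

In the chart at $x$, this means setting the center coordinate to zero and solving $u=\phi_1(s)$, $s=\phi_2(u)$. The functions $\phi_1,\phi_2$ have size and slope $o(1)$. By the contraction principle, $h$ is well defined, continuous and close to the identity. In particular, it is homotopic to the identity.

Since $hx\sim_*j^*x$, the relations (3) hold with $h$ in place of $j^*$. They hold for $*=cs,cu$, and therefore for $*=c$.

If $hx=hy$, it follows that $x\sim_cy$. Over a center plaque, the map $(x,v)\mapsto\exp_xv$ on small vectors of $N^s\oplus N^u$ is $C^1$-close to the identity. It is thus injective, and $x=y$.

So $h$ is a homeomorphism carrying the three foliations of $f$ to those of $g$. Finally, $ghx$ and $hfx$ are close points of one center plaque. Interpolating in that plaque gives $gh\simeq hf$. ∎

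*Proof of Theorem C.* Let $f$ be shrinking. Let $\mathcal S$ be the set of maps in $\mathrm{PH}(M)$ that can be made into coherent systems equivalent to $f$. These systems are shrinking by Lemma 1.

By Proposition 4, the neighborhood $\mathcal U$ of any $g_*$ is either disjoint from $\mathcal S$ or contained in it. So $\mathcal S$ is open and closed, and it contains $\mathcal C(f)$.

For $g\in\mathcal S$, apply Lemma 3 to $g$ and $g^{-1}$, with $g_*=g$. Two $\delta$-close center $\delta$-pseudo-orbits then share their $cs$-plaques and $cu$-plaques, hence their center plaques. So $g$ is plaque expansive. ∎

## 4. Proof of Theorem A

### 4.1. The non-integrable case

If $\mathfrak g^c$ is not a subalgebra, then one of $\mathfrak g^{cs},\mathfrak g^{cu}$ is not. By symmetry assume it is $\mathfrak g^{cs}$.

A $C^1$ integral manifold of a smooth distribution is smooth, and brackets of vector fields in the distribution are tangent to it. By left invariance, a single integral manifold of $E_f^{cs}$ would make $\mathfrak g^{cs}$ a subalgebra. So $f$ has no $cs$-family.

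By Lemma 2, having a $cs$-family is open and closed in $\mathrm{PH}(M)$. Hence no element of $\mathcal C(f)$ has one. This proves part 2.

### 4.2. Nests in group coordinates

Assume now that $\mathfrak g^c$ is a subalgebra. By Theorem C it suffices to show that every nest is trivial.

Put $\mathfrak u=\mathfrak g^u$ and $\mathfrak h=\mathfrak g^{cs}$. Let $U,H,C$ be the connected subgroups with Lie algebras $\mathfrak u,\mathfrak h,\mathfrak g^c$. Since $A^{-1}$ contracts $U$, the map $\exp:\mathfrak u\to U$ is a diffeomorphism, and $u\mapsto zu$ identifies $U$ with $W^u(z)$. For a left-invariant metric this identification is an isometry.

Multiplication by $w$ on $\mathfrak g_w$ is a derivation $\partial$. It generates automorphisms $\tau_t$ of $G$ preserving $U$ and $H$. If $u\in U\cap H$, the curve $\tau_t(u)$ is smooth in both subgroups. It is constant because $\mathfrak u\cap\mathfrak h=0$, and it tends to $1$ as $t\to-\infty$. Thus
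$$U\cap H=\{1\}.\tag{4}$$

Take a nest and fix $p_0\in K$. Write $e_n(p)=e_n(p_0)u_n(p)$, with $u_n:D_n\to U$. By (N1), all the $u_n$ take values in one compact set. By (N3), there is a neighborhood $O$ of $1$ in $U$ such that
$$u_n(D_{n+1})\,O\subset u_n(D_n)\qquad\text{for all }n.\tag{5}$$

Lift the homotopy of (N2) to $G$. It starts at a map $p\mapsto\tilde zA(u_n(p))$, and its tracks lie in left cosets of $C$. So it ends at $p\mapsto\tilde zc_nu_{n+1}(p)$ for some $c_n\in C$. The automorphism $\alpha_n(y)=c_n^{-1}A(y)c_n$ preserves $H$, and
$$u_{n+1}(p)H=\alpha_n(u_n(p))H\qquad(p\in D_{n+1}).\tag{6}$$

We will show that $u_n=1$ on $K$, first modulo the radical and then inside it.

### 4.3. The semisimple quotient

Let $\mathfrak r$ be the solvable radical, $\mathfrak l=\mathfrak g/\mathfrak r$, and $S$ the connected adjoint group of $\mathfrak l$. Bars denote images in $\mathfrak l$ or $S$, and induced automorphisms. The radical is $A$-invariant, so the grading descends and $\mathfrak l=\bar{\mathfrak h}\oplus\bar{\mathfrak u}$. Our goal here is
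$$u_n(K)\subset\exp(\mathfrak u\cap\mathfrak r)\qquad\text{for all }n.\tag{7}$$
We may assume $\bar{\mathfrak u}\ne0$.

We use the following standard facts about semisimple Lie algebras [Kn].

- The derivation induced by $\partial$ equals $\operatorname{ad}a$ for some $a$. Necessarily $a\in\mathfrak l_0\subset\bar{\mathfrak h}$.
- Since $\operatorname{ad}a$ is diagonalizable over $\mathbb R$, some Cartan involution $\theta$ satisfies $\theta a=-a$. For the associated inner product, $(\operatorname{ad}W)^{\mathsf T}=-\operatorname{ad}\theta W$. In particular, $\bar{\mathfrak h}\perp\bar{\mathfrak u}$.
- The subalgebras $\mathfrak l_{\le0}$ and $\mathfrak l_{\ge0}$ are parabolic. By the Iwasawa decomposition, their connected subgroups are cocompact in $S$.

These two subalgebras normalize $\bar{\mathfrak h}$ and $\bar{\mathfrak u}$ respectively. Hence
$$X=S\bar{\mathfrak h},\qquad Y=S\bar{\mathfrak u}$$
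are compact submanifolds of Grassmannians of $\mathfrak l$. Each $\bar\alpha_n$ preserves $X$ and $Y$ and fixes $\bar{\mathfrak h}$. The map $U\to X$, $u\mapsto\bar u\bar{\mathfrak h}$, is a submersion. Fix a Riemannian distance $d$ on $X$.

Represent subspaces by unit decomposable multivectors. For $x,y\in X$ and $\xi\in Y$ transverse to both, put
$$\beta_{x,y}(\xi)=\log\frac{|x\wedge\xi|}{|y\wedge\xi|}.$$
For a linear automorphism $\alpha$, the difference $\beta_{\alpha x,\alpha y}(\alpha\xi)-\beta_{x,y}(\xi)$ does not depend on $\xi$. So oscillations of $\beta$ are invariant.

**Lemma 5.** *Let $\Omega$ be a symmetric open neighborhood of $1$ in $S$, and let*
$$Z=\{(x,\xi)\in X\times Y: sx\text{ is transverse to }\xi\text{ for every }s\in\Omega\}.$$
*There are $\kappa_1,\kappa_2>0$ such that, whenever $(x,\xi),(y,\xi)\in Z$,*
$$|\beta_{x,y}(\xi)|\le\kappa_1d(x,y),\qquad\sup_{s\in\Omega}\beta_{x,y}(s\xi)\ge\beta_{x,y}(\xi)+\kappa_2d(x,y).$$

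*Proof.* First, $Z$ is compact. Suppose that $sx$ is not transverse to $\xi$, where $s\in\Omega$. Every nearby pair has the form $(s_1x,s_2\xi)$ with $s_1,s_2$ near $1$. The element $s_2ss_1^{-1}\in\Omega$ shows that this pair also lies outside $Z$. So $Z$ is closed.

The function $\log|x\wedge\xi|$ is smooth near $Z$. This gives the first inequality.

For a transverse pair, let $\pi_{x,\xi}$ be the projection onto $\xi$ along $x$. Define $F(x,\xi)\in\mathfrak l^*$ by $F(x,\xi)(W)=\operatorname{tr}(\pi_{x,\xi}\operatorname{ad}W)$. Differentiating a determinant gives
$$\frac d{dt}\Big|_{t=0}\beta_{x,y}(e^{t\operatorname{ad}W}\xi)=\big(F(x,\xi)-F(y,\xi)\big)(W).\tag{8}$$

*Claim: $F(\cdot,\xi)$ is an injective immersion on the set of $x\in X$ transverse to $\xi$.*

By equivariance, take $\xi=\bar{\mathfrak u}$. A transverse $x$ is a graph over $\bar{\mathfrak h}$, so $e^{-t\operatorname{ad}a}x\to\bar{\mathfrak h}$ as $t\to\infty$. The orbit $\bar U\bar{\mathfrak h}$ is open in $X$ and invariant under this flow. Hence $x=\bar u\bar{\mathfrak h}$ for some $\bar u\in\bar U$, and
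$$F(x,\bar{\mathfrak u})=\chi\circ\bar u^{-1},\qquad\text{where }\chi=F(\bar{\mathfrak h},\bar{\mathfrak u}).$$
It therefore suffices to show that the stabilizer of $\chi$ in $\bar U$ is trivial.

Let $0\ne W\in\bar{\mathfrak u}$ and $T=\operatorname{ad}W$. Let $\pi$ be the orthogonal projection onto $\bar{\mathfrak u}$. Since $T\pi=\pi T\pi$, we have, in Hilbert–Schmidt norms,
$$\chi([W,-\theta W])=\operatorname{tr}\big(\pi(TT^{\mathsf T}-T^{\mathsf T}T)\big)=\|\pi T\|^2-\|T\pi\|^2=\|\pi T(1-\pi)\|^2.$$
This is positive, because $a\in\bar{\mathfrak h}$ and $Ta=-[a,W]$ is a nonzero element of $\bar{\mathfrak u}$. So the stabilizer is discrete. It is also invariant under conjugation by $e^{-t\operatorname{ad}a}$, which fixes $\chi$ and contracts $\bar U$. It is therefore trivial, proving the claim.

By the claim and compactness, there is $\kappa>0$ with
$$|F(x,\xi)-F(y,\xi)|\ge\kappa\,d(x,y)\qquad\text{for }(x,\xi),(y,\xi)\in Z.$$
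Choose $t_0>0$ such that $e^{t\operatorname{ad}W}\in\Omega$ for $|t|\le t_0$ and $|W|=1$. In this range, the pairs $(x,e^{t\operatorname{ad}W}\xi)$ with $(x,\xi)\in Z$ form a compact set of transverse pairs. So the second $t$-derivative of $\beta_{x,y}(e^{t\operatorname{ad}W}\xi)$ is bounded by a constant times $d(x,y)$.

Choose a unit vector $W$ maximizing (8). Taylor's formula, with a fixed small $t>0$, gives the second inequality. ∎

Now put
$$X_n=\{\bar u_n(p)\bar{\mathfrak h}:p\in D_n\},\qquad X_n'=\{\bar u_n(p)\bar{\mathfrak h}:p\in D_{n+1}\}.$$
By (6), $X_{n+1}=\bar\alpha_nX_n'$.

There is a symmetric open neighborhood $\Omega$ of $1$ with $\Omega X_n'\subset X_n$ for all $n$. Indeed, for $s$ near $1$,
$$s\bar u\bar{\mathfrak h}=\bar u(\bar u^{-1}s\bar u)\bar{\mathfrak h}\in\bar u\bar O\bar{\mathfrak h},$$
uniformly for $u$ in a compact set, and (5) applies.

Let $Y_n$ be the set of $\xi\in Y$ transverse to every element of $X_n$. It contains $\bar{\mathfrak u}$, and
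$$X_n'\times Y_n\subset Z,\qquad\bar\alpha_n(\Omega Y_n)\subset Y_{n+1}.$$

Fix $p\in K$. Put $x_n=\bar u_n(p)\bar{\mathfrak h}$ and $y=\bar{\mathfrak h}$, both of which lie in $X_n'$. Let $\omega_n$ be the oscillation of $\beta_{x_n,y}$ on $Y_n$. Lemma 5 and invariance of oscillations give
$$\omega_n\le2\kappa_1d(x_n,y),\qquad\omega_{n+1}\ge\omega_n+\kappa_2d(x_n,y)\ge\Big(1+\frac{\kappa_2}{2\kappa_1}\Big)\omega_n.$$
The sequence $\omega_n$ is bounded, so it vanishes identically. Hence $x_n=y$ for all $n$.

Thus $\bar u_n(p)$ fixes both $\bar{\mathfrak h}$ and $\bar{\mathfrak u}$. It therefore fixes $\chi$, so it equals $1$. Write $u_n(p)=\exp W$. Then $\operatorname{ad}\bar W$ is nilpotent with exponential $1$, so $\bar W=0$. This proves (7).

### 4.4. The radical

Let $\mathfrak r_0=\mathfrak r$ and $\mathfrak r_{i+1}=[\mathfrak r_i,\mathfrak r_i]$. These ideals are invariant under all automorphisms. So $\mathfrak r_i=\mathfrak u_i\oplus\mathfrak h_i$, where $\mathfrak u_i=\mathfrak u\cap\mathfrak r_i$ and $\mathfrak h_i=\mathfrak h\cap\mathfrak r_i$. Let $R_i,U_i,H_i$ be the corresponding connected subgroups.

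Connected normal Lie subgroups of a simply connected Lie group are closed and simply connected. So the quotient map of Lie algebras integrates to a homomorphism
$$\pi_i:R_i\to V_i:=\mathfrak r_i/(\mathfrak h_i+\mathfrak r_{i+1}).$$
Its restriction to $U_i$ is a submersion with kernel $U_{i+1}$. Each $\alpha_n$ induces a linear automorphism $L_n$ of the vector space $V_i$.

Since $R_i/R_{i+1}$ is connected and abelian, $R_i=U_iR_{i+1}H_i$. Downward induction gives $R_i=U_iH_i$.

Let $p\in D_{n+1}$ with $u_n(p)\in U_i$. Then $\alpha_n(u_n(p))\in U_iH_i$. By (4) and (6), its $U_i$-factor is $u_{n+1}(p)$. Hence
$$u_{n+1}(p)\in U_i,\qquad\pi_iu_{n+1}(p)=L_n\pi_iu_n(p).\tag{9}$$
The same argument with $\alpha_n^{-1}$ shows that $u_{n+1}(p)\in U_i$ implies $u_n(p)\in U_i$.

We prove by induction on $i$ that $u_n(K)\subset U_i$ for all $n$. The case $i=0$ is (7). Assume the statement for $i$, and put
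$$Q_n=\pi_i(u_n(D_n)\cap U_i),\qquad Q_n'=\pi_i(u_n(D_{n+1})\cap U_i).$$
These sets lie in a ball of fixed radius $r_1$ about $0$, and $Q_{n+1}=L_nQ_n'$. By (5), $Q_n$ contains the $\varepsilon_1$-neighborhood of $Q_n'$, for a fixed $\varepsilon_1\in(0,r_1)$.

For $\ell_0\in V_i^*$, put $\ell_{n+1}=\ell_n\circ L_n^{-1}$ and $m_n=\sup_{Q_n}|\ell_n|$. Then
$$m_{n+1}=\sup_{Q_n'}|\ell_n|\le m_n-\varepsilon_1\|\ell_n\|\le(1-\varepsilon_1/r_1)m_n.$$
So $m_n\to0$. For $p\in K$, the number $\ell_n(\pi_iu_n(p))$ is independent of $n$ by (9), and its modulus is at most $m_n$. It therefore vanishes.

Since $\ell_0$ was arbitrary, $\pi_iu_n(p)=0$. Thus $u_n(p)\in U_{i+1}$, completing the induction.

For large $i$ we have $U_i=\{1\}$. So the nest is trivial, and Theorem A is proved. ∎

## 5. Proof of Theorem B

By Theorem C it suffices to show that all the listed systems are shrinking. Section 4 treats affine maps, and Lemma 1 treats equivalences.

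**Anosov flows.** Take a nest for $\varphi_1$. In flow boxes, a center homotopy lifts to a continuous time function. So $e_{n+1}(p)=\varphi_{\tau(p)}e_n(p)$ for a continuous $\tau$. Both $e_n$ and $e_{n+1}$ take values in strong unstable discs, so $\tau$ is locally constant, hence constant. Therefore
$$e_n=\varphi_{t_n}\circ e_0|_{D_n}$$
for some real numbers $t_n$.

Suppose $t_n\le T$ for infinitely many $n$. The maps $\varphi_t$ with $t\le T$ are uniformly Lipschitz on strong unstable leaves. By (N3), there is $\varepsilon'>0$ such that, for these $n$, the set $e_0(D_n)$ contains the leafwise $\varepsilon'$-neighborhood of $e_0(D_{n+1})$. Then $e_0(D_0)$ contains arbitrarily large balls of an unbounded leaf, contradicting (N1).

Hence $t_n\to+\infty$. The diameter of $e_0(D_n)=\varphi_{-t_n}e_n(D_n)$ tends to zero, so the nest is trivial.

**Center leaves at positive distance.** Lift $f$, $e_0$ and the successive homotopies to the covering space, keeping the notation. For $p,q\in K$, the points $f^{-n}e_n(p)$ and $f^{-n}e_n(q)$ lie on the center leaves of $e_0(p)$ and $e_0(q)$. By (N1) their distance tends to zero, so these leaves coincide.

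Thus the connected set $e_0(K)$ lies in the intersection of one center leaf with one unstable leaf. That intersection is countable, so $e_0(K)$ is a point.

**Products.** Each coordinate projection of a nest is a nest. If both projections are trivial, so is the original nest.

**Center extensions and quotients.** Unstable leaves are complete and simply connected. So $q$ restricts to uniformly bi-Lipschitz diffeomorphisms between them. A nest for $f'$ therefore projects to a nest for $f$, and one is trivial exactly when the other is. It remains to show that every nest for $f$ lifts.

Lift $e_0$ into an unstable leaf. Given the lift $e_n'$, lift the homotopy of (N2), starting at $f'e_n'$. The lifted homotopy is a center homotopy, and it ends at some lift $\tilde e$ of $e_{n+1}$.

Let $e_{n+1}'$ be the lift of $e_{n+1}$ into an unstable leaf that agrees with $\tilde e$ at one point. Since $D_{n+1}$ is a ball, these two lifts are homotopic through lifts. The tracks lie in fibres, hence in center leaves. So $e_{n+1}'\simeq f'e_n'$, and the maps $e_n'$ form a nest. ∎

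## 6. The deformation hypothesis cannot be removed

One cannot replace $\mathcal C(f)$ in Theorem A by the isotopy class of $f$. The following example also gives a negative answer to [FPS, Question 1]. It is a direct application of the bundle-switching construction of [HHU], developed in higher dimensions by Hammerlindl ([Ha]; see also [UY, §3.1]). It is included to show sharpness, with no claim of priority.

**Proposition 6.** *There is a smooth, dynamically incoherent, partially hyperbolic diffeomorphism of $\mathbb T^4$ with bundle dimensions $(1,2,1)$ that is isotopic to a linear Anosov map with the same bundle dimensions.*

We use the following result [Ha, Theorem 3.1 and Corollary 2.3]. Let a compact invariant set $Z$ contain the chain recurrent set and carry a splitting $E\oplus E'$ in which $E$ dominates. Suppose that every orbit outside $Z$ has, at some point, a subspace of dimension $\dim E$ whose nonzero vectors accumulate in direction on $E$ under both forward and backward iteration. Then the dominated splitting extends to the manifold. Moreover, uniform contraction or expansion of a continuous invariant bundle can be checked on the nonwandering set.

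*Proof.* Let $B\in\mathrm{SL}_2(\mathbb Z)$ be hyperbolic. Take an annulus inside a disc of $\mathbb T^2$, with coordinates $(t,\vartheta)\in(-3,3)\times S^1$. Isotope $B$ to a diffeomorphism $f_0$ with $f_0(t,\vartheta)=(t/2,\vartheta)$ for $|t|\le2$.

Choose $A\in\mathrm{SL}_2(\mathbb Z)$ with positive eigenvalues $\mu,\mu^{-1}$ and eigenvectors $v_s,v_u$, where
$$\mu^{-1}>\max(2,\|B^{\pm1}\|,\|Df_0^{\pm1}\|).$$
On $|t|<1$, modify $f_0$ to $f(t,\vartheta)=(k(t),\vartheta)$, where $k'>0$, $|k(t)|\le|t|/2$, and $k(t)=\mu^2t$ near $0$. The circle $c=\{t=0\}$ is an attractor. Let $Q$ be the complement of its basin.

Choose a continuous $\gamma:\mathbb T^2\to\mathbb R$ that is smooth off $c$ and equals $|t|^{1/2}$ near $c$. The function $\eta=\gamma\circ f-\mu\gamma$ vanishes near $c$, so it is smooth. Define
$$F(x,y)=(f(x),Ay+\eta(x)v_s).$$
This map is isotopic to $B\times A$. The map $\Theta(x,y)=(x,y+\gamma(x)v_s)$ conjugates $f\times A$ to $F$, and is smooth off $c\times\mathbb T^2$.

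The set $Z=(Q\cup c)\times\mathbb T^2$ contains the chain recurrent set. It is partially hyperbolic, with $E^u=\mathbb Rv_u$ and
$$E^s=\mathbb Rv_s,\quad E^c=D\Theta(T\mathbb T^2\oplus0)\quad\text{over }Q,$$
$$E^s=\mathbb R\partial_t,\quad E^c=\langle v_s,\partial_\vartheta\rangle\quad\text{over }c.$$

Apply the extension theorem to $F$ with the invariant line $\mathbb Rv_u$. Then apply it to $F^{-1}$ with the line $\mathbb R\partial_t$, at points where $t\ne0$ is small. Under forward iteration of $F$, this line converges to $E^s$ over $c$. For backward iteration, note that
$$D\Theta^{-1}\partial_t=\partial_t-\gamma'(t)v_s$$
has a nonzero $v_s$-component. This component grows like $\mu^{-n}$, exponentially faster than the base component. So the line converges to $E^s$ over $Q$.

The two resulting dominated splittings combine into a partially hyperbolic splitting of $\mathbb T^4$.

Off $c\times\mathbb T^2$, the same comparison of backward growth gives $E^{cu}=D\Theta(T\mathbb T^2\oplus\mathbb Rv_u)$. This distribution is smooth and integrable. In eigencoordinates $(y_s,y_u)$, its leaves near $c\times\mathbb T^2$ are the graphs $y_s=b+|t|^{1/2}$, for $t>0$ and for $t<0$.

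Suppose a foliation is tangent to $E^{cu}$. Fix $b,\vartheta,y_u$. Each branch of the cusp $y_s=b+|t|^{1/2}$ lies in a leaf and has finite length. Leaves are complete, so near the cusp point both branches lie in the local leaf through that point.

At that point $E^{cu}=\{dt=0\}$, so the local leaf is a graph over $(\vartheta,y_s,y_u)$. But the points with parameters $t$ and $-t$ have the same projection, a contradiction. ∎
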